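\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Gm}{\mathbb{G}_{m}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Spec}{\operatorname{Spec}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
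\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Free curves and rational surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on a rationally connected manifold of dimension at least $2$ with nef second Chern character, every finite set of points lies on a rational surface. In particular, the theorem of de Jong and Starr on rational surfaces in Fano manifolds holds with no assumption on the pseudo-index or on the spaces of rational curves. We deduce this from the uniruledness of all positive-dimensional spaces of rational curves through one or two very general points. The arguments also apply to complete rational curves on quasiprojective varieties.
\end{abstract}

\maketitle

\section{Introduction}

Positivity of the first Chern class forces a complex projective manifold $X$ to contain many rational curves. If $X$ is Fano, then \cite{Mori79} produces a rational curve through each point of $X$, and \cite{Campana92}, \cite{KMM92} show that $X$ is rationally connected. Thus any finite subset of $X$ lies on a single rational curve.

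It is much harder to find rational surfaces. De Jong and Starr proposed that they should be governed by the second Chern character $\ch_{2}(X) = \frac{1}{2}(c_{1}(X)^{2} - 2c_{2}(X))$. For a hypersurface of degree $d$ in $\PP^{m}$ this class is nef (non-negative on every surface) when $d^{2} \leq m+1$, which is essentially the range of the Tsen--Lang theorem for function fields of surfaces. Since a rational curve in a space of rational curves on $X$ sweeps out a rational surface, their work leads to the following problem.

\begin{question} \label{ques:main}
Let $X$ be a Fano manifold of dimension at least $2$ such that $\ch_{2}(X)$ is nef. Is $X$ covered by rational surfaces? Are the spaces of free rational curves of large degree on $X$ uniruled?
\end{question}

\cite{dJS07} finds a rational surface through a general point under two further assumptions: the pseudo-index of $X$ is at least $3$, and certain spaces of rational curves satisfy an irreducibility hypothesis. \cite{AC12} studies the curves of minimal degree through a general point and finds a rational surface through that point when these curves have anticanonical degree at least $3$. Stronger results are known for special classes such as low degree complete intersections and homogeneous spaces (\cite{dJS06}, \cite{dJHS11}). For an arbitrary $X$ and curves of arbitrary degree, the main difficulty is that a free curve can break into non-free pieces, and at such a point we have no control over the singularities of the Kontsevich space.

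\subsection{Main results: rational surfaces}

We give a positive answer to both parts of Question \ref{ques:main}. We do not need $X$ to be Fano, and we only need to test $\ch_{2}$ against surfaces through a very general point.

\begin{definition} \label{defi:gennef}
Let $\cE$ be a vector bundle on a smooth complex projective variety $X$. We say that $\ch_{2}(\cE)$ is generically nef if there is a countable union $Z$ of proper closed subsets of $X$ such that $\ch_{2}(\cE) \cdot \Sigma \geq 0$ for every integral surface $\Sigma \not\subset Z$.
\end{definition}

Our first result is a two-dimensional analogue of the rational connectedness of Fano manifolds.

\begin{theorem} \label{theo:finitesets}
Let $X$ be a smooth complex projective rationally connected variety of dimension at least $2$. Suppose that $\ch_{2}(X)$ is generically nef. Then every finite subset of $X$ is contained in an irreducible rational surface.
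\end{theorem}

In fact the surface can be chosen to contain a prescribed free curve, and its degree is bounded by a universal function of the degree of the curve.

\begin{theorem} \label{theo:freecurve}
Let $X \subset \PP^{m}$ be a smooth complex projective variety such that $\ch_{2}(X)$ is generically nef. Let $C \subset X$ be an integral rational curve of degree $\delta$ whose normalization is free and which satisfies $-K_{X} \cdot C \geq 3$. Then $C$ is contained in an irreducible rational surface in $X$ of degree at most $4\delta^{2}$.
\end{theorem}

\subsection{Main results: moduli spaces}

Both theorems are consequences of a statement about the evaluation maps $\ev: \Mbar_{0,r}(X) \to X^{r}$ on the coarse Kontsevich spaces.

\begin{theorem} \label{theo:moduli}
Let $X$ be a smooth complex projective variety of dimension $n$ such that $\ch_{2}(X)$ is generically nef. Let $Y$ be an irreducible component of $\Mbar_{0,r}(X)$ and suppose that either
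\begin{enumerate}
\item $r=1$ and $Y$ contains a free curve of anticanonical degree at least $3$, or
\item $r=2$ and $Y$ contains a very free curve of anticanonical degree at least $n+2$.
\end{enumerate}
Then every point of $Y$ lies on a rational curve in $Y$ that is contracted by $\ev$. In particular, every component of $\Mbar_{0,0}(X)$ that contains a free curve of anticanonical degree at least $3$ is uniruled.
\end{theorem}

The degree bounds are optimal: they say exactly that the general fiber of $\ev|_{Y}$ has positive dimension. Some positivity beyond the Fano condition is also needed, since \cite{Starr03} gives Fano hypersurfaces with spaces of rational curves of general type.

\begin{remark}
Rational simple connectedness in the sense of \cite{dJS06} asks for rational connectedness of the fibers of the two-point evaluation map on suitable components. Theorem \ref{theo:moduli}.(2) gives uniruledness on all components. We do not prove rational connectedness.
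\end{remark}

As in \cite{dJS07}, we compute a canonical class by Grothendieck--Riemann--Roch and apply the theorem of Miyaoka and Mori. (Such computations appear in \cite{dJS17} for the virtual canonical class of the Kontsevich space and in \cite{Druel06}, \cite{AC12} for minimal curves.) On the Kontsevich space, a component of large degree that splits off from the marked points contributes with the wrong sign. We instead use a compactification by quasimaps, in the spirit of \cite{Givental96} and \cite{CFK10}, which forgets these components. We have no obstruction theory on the resulting singular variety, and we only examine it along a complete intersection curve, usually of high genus, in its smooth locus. The new ingredient is that along such a curve we can produce tangent vectors from sections of the normal sheaf \emph{with poles} on the forgotten components. This reverses the sign of all the bad terms and gives the inequality in Theorem \ref{theo:inequality}, which holds with no positivity assumption on $X$.

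\subsection{Main results: log setting}

The same proof works for complete rational curves on an open variety when we use the log tangent bundle.

\begin{theorem} \label{theo:log}
Let $X$ be a smooth complex projective variety and let $\Delta$ be a reduced SNC divisor on $X$. Suppose that $\ch_{2}(T_{X}(-\log \Delta))$ is generically nef. Then the conclusions of Theorem \ref{theo:freecurve} and Theorem \ref{theo:moduli} hold whenever the free (or very free) curve in the statement is disjoint from $\Delta$.
\end{theorem}

\section{Preliminaries}

We work over $\CC$. Varieties are integral, and a rational surface in $X$ is a closed subvariety birational to $\PP^{2}$; it may be singular. For a ring $R$ we write $R[\eta]$ for the ring of dual numbers over $R$.

\subsection{Rational curves}

Let $X$ be a smooth projective variety of dimension $n$ and let $r \in \{1,2\}$. For a non-constant map $f: \PP^{1} \to X$ consider the condition
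\begin{equation} \label{eq:free}
H^{1}(\PP^{1}, f^{*}T_{X}(-r)) = 0.
\end{equation}
It means that $f$ is free if $r=1$ and very free if $r=2$. We use two standard facts (see \cite[Section II.3]{Kollar96} or \cite[Chapter 4]{Debarre01}).
\begin{itemize}
\item If \eqref{eq:free} holds, then the evaluation map from the stack of $r$-pointed stable maps to $X^{r}$ is smooth at $f$. If $e = \deg f^{*}T_{X}$, its relative dimension is $e-2$ for $r=1$ and $e-n-1$ for $r=2$.
\item Every non-constant map $\PP^{1} \to X$ whose image contains $r$ very general points satisfies \eqref{eq:free}.
\end{itemize}

We will find rational curves on moduli spaces using the following theorem.

\begin{theorem}[{\cite{MM86}, \cite[II.5.8 Theorem]{Kollar96}}] \label{theo:mm}
Let $Y$ be a projective variety and let $A$ be a nef $\QQ$-Cartier divisor on $Y$. Suppose that $B$ is a smooth projective curve in the smooth locus of $Y$ with $K_{Y} \cdot B < 0$. Then every point of $B$ lies on a rational curve $L \subset Y$ such that
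\begin{equation*}
A \cdot L \leq 2 \dim(Y) \frac{A \cdot B}{-K_{Y} \cdot B}.
\end{equation*}
\end{theorem}

\begin{lemma} \label{lemm:specialize}
Let $g: Y \to T$ be a morphism of projective varieties, let $\cH$ be a nef $\QQ$-Cartier divisor on $Y$, and let $0 \leq c \leq \infty$. Consider the set of points of $Y$ lying on a rational curve $L$ that is contracted by $g$ and satisfies $\cH \cdot L \leq c$. Either this set is all of $Y$ or it is contained in a countable union of proper closed subsets.
\end{lemma}

\begin{proof}
Such curves form countably many families. In the second case there is nothing to prove, so we may suppose one family is dominant. Then every point of $Y$ lies on a limit of its members in the Chow variety. Each component of this limit is rational and is contracted by $g$, and it has $\cH$-degree at most $c$ because $\cH$ is nef.
\end{proof}

\subsection{Stable maps} \label{sect:stablemaps}

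The coarse space $\Mbar_{0,r}(\PP^{m},\delta)$ is a normal projective variety with quotient singularities, and the maps with singular domain form a divisor called the boundary (\cite{FP97}). It carries a nef $\QQ$-Cartier divisor $\cH$ with the following property (\cite{Pandharipande99}): if $S \to B$ is a family of curves over a smooth projective curve and $f: S \to \PP^{m}$ induces a map from $B$ to the Kontsevich space, then the degree of $\cH$ on $B$ is the degree of the $2$-cycle $f_{*}[S]$.

The next lemma expresses the familiar principle that locally trivial deformations are tangent to the boundary.

\begin{lemma} \label{lemm:logtangent}
Let $R$ be the local ring of a smooth curve at a closed point. Let $S_{R} \to \Spec R$ be a family of $r$-pointed prestable curves of genus $0$ with smooth generic fiber, equipped with a map to $\PP^{m}$ of degree $\delta>0$ on the fibers. Let $\theta$ be a function on $\Mbar_{0,r}(\PP^{m},\delta)$ that is regular near the image of the closed point and vanishes only along the boundary.

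Suppose we extend this family of maps over $R[\eta]$ by a deformation that is locally trivial on $S_{R}$. Then $\theta$ pulls back to $\theta_{0}(1 + a\eta)$ for some $\theta_{0}, a \in R$.
\end{lemma}

\begin{proof}
We may complete $R$. The stack of prestable genus $0$ maps to $\PP^{m}$ is smooth over the stack of prestable curves. Thus it is smooth, and on a smooth chart the locus of singular domains is the normal crossings divisor defined by the smoothing parameters $s_{1},\ldots,s_{k}$ of the nodes. The pullback of $\theta$ under stabilization vanishes only on this divisor, so it is a unit times a monomial in the $s_{j}$.

Lift the given $R[\eta]$-point to the chart. The pullback of $s_{j}$ generates the ideal of the image in $\Spec R[\eta]$ of the relative singular scheme at the $j$th node. By local triviality this ideal is extended from $R$. Hence $\theta$ pulls back to an element of $R$ times a unit of $R[\eta]$.
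\end{proof}

\section{Spaces of quasimaps} \label{sect:quasimaps}

In this section we compactify the space of rational curves through one or two points and describe the surface lying over a curve in the compactification. The following notation is in force through the end of Section \ref{sect:canonical}.

\begin{notation} \label{nota:setup}
Let $X \subset \PP^{m}$ be a smooth projective variety of dimension $n$ and let $\Delta$ be a reduced SNC divisor on $X$, possibly empty. Set $\cE = T_{X}(-\log \Delta)$. Fix $r \in \{1,2\}$ and a degree $\delta > 0$. If $r=1$ we fix a very general point $x \in X$, and if $r=2$ we fix a very general pair $(x,y) \in X^{2}$. We choose coordinates so that $x = (1:0:\ldots:0)$.
\end{notation}

\subsection{The compactification} \label{sect:compactification}

Let $P$ be the affine space of tuples $F = (F_{0},\ldots,F_{m})$ of polynomials in $z$ of degree at most $\delta$ such that
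\begin{equation*}
F(0) = (1,0,\ldots,0), \qquad \text{and also} \quad F_{0}'(0) = 0 \quad \text{if } r=1.
\end{equation*}
We also view the $F_{i}$ as sections of $\cO_{\PP^{1}}(\delta)$, and we let $P^{\circ} \subset P$ be the open set of tuples with no common zero on $\PP^{1}$. Rescaling $z$ defines an action of $\Gm$ for which the coefficient $F_{ij}$ of $z^{j}$ in $F_{i}$ has weight $j$. The only fixed point is the constant tuple $o$. Thus $W = (P \setminus \{o\})/\Gm$ is a weighted projective space, with open subset $W^{\circ} = P^{\circ}/\Gm$.

The extra condition for $r=1$ is a normalization. The substitution $z \mapsto z/(1+cz)$ replaces $F$ by $(1+cz)^{\delta}F(z/(1+cz))$, which adds $\delta c$ to $F_{0}'(0)$. So the scheme of degree $\delta$ maps sending $0$ to $x$ is isomorphic to $\mathbb{G}_{a} \times P^{\circ}$.

Consider the closed subscheme of $P^{\circ}$ parametrizing maps to $X$, which in the case $r=2$ are also required to send $\infty$ to $y$. It is smooth, since all of these maps satisfy \eqref{eq:free}. Let $\widehat{M}$ be a connected component that contains a curve disjoint from $\Delta$. All curves in $\widehat{M}$ pass through $x \notin \Delta$ and have degree $0$ on $\Delta$, so all are disjoint from $\Delta$. Let $e$ be their anticanonical degree.

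The quotient $M = \widehat{M}/\Gm$ is a normal closed subvariety of $W^{\circ}$. It maps bijectively onto a component of the locus of maps with smooth domain in the fiber of $\ev: \Mbar_{0,r}(X) \to X^{r}$ over our fixed points. We assume that $\dim M \geq 1$. Let
\begin{equation*}
\nu: \Mbar \to W
\end{equation*}
be the normalization of the closure of $M$ in $W$. Then $M = \nu^{-1}(W^{\circ})$. We denote by $D$ the reduced sum of the divisorial components of $\Mbar \setminus M$ and by $A$ the ample $\QQ$-Cartier class $\nu^{*}\cO_{W}(1)$.

Since $\Mbar$ is normal and $\nu$ is finite, there is an open set $V \subset \Mbar$ whose complement has codimension at least $2$ such that:
\begin{enumerate}
\item $V$ and $D \cap V$ are smooth and $V \setminus M = D \cap V$,
\item the restriction of $\nu$ to $D \cap V$ is unramified, and
\item the natural rational map $\mu: \Mbar \dashrightarrow \Mbar_{0,r}(\PP^{m},\delta)$ is regular on $V$.
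\end{enumerate}
The maps to $\PP^{m}$ with smooth domain through our fixed points are parametrized by a closed subvariety of $W^{\circ}$. It follows that $\mu$ takes a point of $V$ to the boundary exactly when that point lies on $D$.

\begin{lemma} \label{lemm:generators}
Let $p \in V$. If $p \notin D$, then $\Omega_{V}$ is generated at $p$ by the differentials of functions regular on $W$ at $\nu(p)$. If $p \in D$, then $\Omega_{V}(\log D)$ is generated at $p$ by these differentials together with $\mu^{*}(d\theta/\theta)$, where $\theta$ is a local equation at $\mu(p)$ for a positive multiple of the boundary.
\end{lemma}

\begin{proof}
The first statement holds because $M$ is a subvariety of $W$. For the second, use the residue sequence $0 \to \Omega_{D} \to \Omega_{V}(\log D)|_{D} \to \cO_{D} \to 0$ near $p$. Differentials of functions on $W$ generate $\Omega_{D}$ by (2). The function $\mu^{*}\theta$ vanishes exactly along $D$, so its logarithmic differential has non-zero residue.
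\end{proof}

\subsection{The surface over a curve} \label{sect:surface}

Let $h: B \to \Mbar$ be a non-constant map from a smooth projective curve whose image meets $M$. We allow ourselves to replace $B$ by finite covers. After extracting roots of the weighted coordinates, we may suppose that $\nu \circ h$ is given by a line bundle $\cL$ and sections $F_{ij} \in H^{0}(B,\cL^{j})$, $j \geq 1$, with no common zero. Set
\begin{equation*}
\ell = \deg \cL = A \cdot h_{*}B > 0.
\end{equation*}
Let $S' \to B$ be the $\PP^{1}$-bundle compactifying the total space of $\cL^{-1}$. Its zero and infinity sections satisfy $\sigma_{0}^{2} = -\ell$ and $\sigma_{\infty}^{2} = \ell$, and $\sigma_{\infty} - \sigma_{0}$ is numerically $\ell$ times a fiber. The $F_{i}$ are sections of $\cO_{S'}(\delta \sigma_{\infty})$. They have finitely many common zeros, none of which lie on $\sigma_{0}$ or above $h^{-1}(M)$. These are the indeterminacy points of a rational map $S' \dashrightarrow X$.

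By semistable reduction (\cite{KKMS73}), after a further cover of $B$ there is a smooth projective surface $S$ with morphisms
\begin{equation*}
\epsilon: S \to S', \qquad \pi: S \to B, \qquad f: S \to X
\end{equation*}
such that $\epsilon$ is birational, $f$ resolves the rational map, and the fibers of $\pi$ are reduced and nodal. A $(-1)$-curve in a fiber meets the rest of the fiber once, so contracting it keeps the fiber reduced and nodal. Thus we may assume:
\begin{equation} \label{eq:minimal}
\text{no $\epsilon$-exceptional $(-1)$-curve is contracted by $f$.}
\end{equation}
In particular $\epsilon$ is an isomorphism away from the indeterminacy points, and we regard $\sigma_{0}$ as a curve on $S$. Since $f^{*}\cO(1)$ differs from $\epsilon^{*}\cO(\delta\sigma_{\infty})$ by an exceptional divisor,
\begin{equation} \label{eq:degree}
\deg f_{*}[S] \leq \delta^{2} \ell.
\end{equation}

Factor $\epsilon$ into blow-ups of points. Let $C_{i}$ and $E_{i}$ be the strict and total transforms on $S$ of the $i$th exceptional curve. As the fibers are reduced, each center is a smooth point of its fiber. We view each fiber of $\pi$ as a tree whose root is the strict transform of the fiber of $S'$. Then $E_{i}$ is the reduced curve consisting of $C_{i}$ and all of its descendants. It has degree $-1$ on $C_{i}$, degree $1$ on the parent of $C_{i}$, and degree $0$ on all other components of fibers. By \eqref{eq:minimal}, no $E_{i}$ is contracted to a point by $f$.

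\begin{notation} \label{nota:divisors}
We define an index set $I$ and divisors $\sigma, \Gamma$ on $S$ as follows.
\begin{itemize}
\item If $r=1$, then $I$ indexes all the blow-ups, $\sigma = \sigma_{0}$, and $\Gamma = \epsilon^{*}\sigma_{\infty}$.
\item If $r=2$, then $I$ indexes the blow-ups whose center is not on the strict transform of $\sigma_{\infty}$, $\sigma$ is the sum of $\sigma_{0}$ and the strict transform of $\sigma_{\infty}$, and $\Gamma = 0$.
\end{itemize}
In both cases we set $E = \sum_{i \in I} E_{i}$.
\end{notation}

Thus $\sigma$ is the sum of the $r$ marked sections, and these are contracted by $f$. From $\omega_{S'/B} = \cO(-\sigma_{0}-\sigma_{\infty})$ we obtain
\begin{equation} \label{eq:omega}
\omega_{\pi} = \cO_{S}(E - \sigma - \Gamma).
\end{equation}
The divisors $\sigma$, $\Gamma$, and $E_{i}$ for $i \in I$ are pairwise orthogonal, and
\begin{equation} \label{eq:intersections}
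E_{i}^{2} = -1, \quad \Gamma^{2} = (2-r)\ell, \quad c_{1}(f^{*}\cE) \cdot \sigma = 0, \quad c_{1}(f^{*}\cE) \cdot \Gamma = (2-r)e\ell.
\end{equation}
Finally we have
\begin{equation} \label{eq:pushforward}
R\epsilon_{*}\cO_{S}(E) = \cO_{S'}.
\end{equation}
Indeed, for a single blow-up with exceptional curve $C$ both $\cO$ and $\cO(C)$ have derived pushforward $\cO$, and \eqref{eq:pushforward} follows by induction using the projection formula.

\section{The log canonical class} \label{sect:canonical}

Our goal in this section is the following inequality. We call $h: B \to \Mbar$ a \emph{test curve} if it is non-constant, its image is contained in $V$, and its image meets the dense open subset of $M$ over which $\widehat{M} \to M$ is smooth.

\begin{theorem} \label{theo:inequality}
Let $h: B \to \Mbar$ be a test curve and let $f: S \to X$ be as in Section \ref{sect:surface}. Set $e_{i} = c_{1}(f^{*}\cE) \cdot E_{i}$. Then
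\begin{equation*}
-(K_{\Mbar} + D) \cdot h_{*}B \ \geq \ \ch_{2}(\cE) \cdot f_{*}[S] + (2-r)\frac{e-2}{2}\,\ell + \sum_{i \in I} \frac{|e_{i}-2|}{2}.
\end{equation*}
\end{theorem}

The left side is the degree of the vector bundle $\cT = h^{*}T_{V}(-\log D)$. We first construct a bundle $\Lambda$ on $B$ with the same generic fiber as $\cT$ and estimate its degree. We then show that a subsheaf of $\Lambda$ of controlled colength is contained in $\cT$.

\subsection{Twisting the normal sheaf}

Sections of $\omega_{\pi}^{-1}$ are vertical vector fields on $S$ that are tangent to every component of every fiber. Since $f^{-1}(\Delta)$ is contained in a union of fibers, the differential of $f$ defines a map $\omega_{\pi}^{-1} \to f^{*}\cE$. It is injective, and its restriction to any component of a fiber not contracted by $f$ is non-zero. Twisting by $-\sigma$ and using \eqref{eq:omega}, we define $\cN$ by the exact sequence
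\begin{equation} \label{eq:normal}
0 \to \cO_{S}(\Gamma - E) \to f^{*}\cE(-\sigma) \to \cN \to 0.
\end{equation}
The generic fiber of $\pi_{*}\cN$ is the space of first order deformations of the generic map that fix the images of the marked points, modulo reparametrization. As $h$ is a test curve, this is the generic fiber of $\cT$.

Split $I$ into $I_{+} = \{ i \in I \mid e_{i} \geq 2\}$ and $I_{-} = \{i \in I \mid e_{i} \leq 1\}$, and correspondingly write $E = E_{+} + E_{-}$. We define
\begin{equation*}
\Lambda = \pi_{*}(\cN(E_{+})).
\end{equation*}
The twisted sheaf has the presentation
\begin{equation} \label{eq:twisted}
0 \to \cO_{S}(\Gamma - E_{-}) \to f^{*}\cE(E_{+}-\sigma) \to \cN(E_{+}) \to 0.
\end{equation}
Although $\cN$ can have torsion along components contracted by $f$, this does not affect $\Lambda$.

\begin{lemma} \label{lemm:torsionfree}
The sheaf $\Lambda$ is torsion-free.
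\end{lemma}

\begin{proof}
Let $b \in B$ have local parameter $\tau$ and fiber $S_{b}$. By the snake lemma applied to \eqref{eq:twisted}, an element of $\Lambda_{b}$ killed by $\tau$ is the same as a section $s$ of $\cO(\Gamma - E_{-})|_{S_{b}}$ which maps to zero in $f^{*}\cE(E_{+}-\sigma)|_{S_{b}}$. Such a section vanishes on every component not contracted by $f$.

Suppose $s \neq 0$. Let $T$ be a connected component of the union of the components of $S_{b}$ on which $s$ is not identically zero. Then $f$ contracts $T$. Let $k$ be the number of nodes at which $T$ meets the rest of $S_{b}$. Since $s$ vanishes at these nodes,
\begin{equation*}
k \leq (\Gamma - E_{-}) \cdot T.
\end{equation*}

First suppose $T$ does not contain the root, and let $C_{i}$ be the component of $T$ closest to the root. Then $\Gamma \cdot T = 0$, $E_{i} \cdot T = -1$, and $E_{j} \cdot T \geq 0$ for $j \neq i$, so $k \leq 1$. However, $T$ meets the parent of $C_{i}$. It also meets the rest of $E_{i}$, because $E_{i}$ is connected and is not contracted by $f$. Thus $k \geq 2$, a contradiction.

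Next suppose $T$ contains the root. Then $E_{j} \cdot T \geq 0$ for all $j$, so $k \leq 2-r$. Since $f$ contracts the root, the value of $F$ at $b$ is $(g,0,\ldots,0)$ for a polynomial $g \neq 1$ with $g(0)=1$. Each zero of $g \in H^{0}(\PP^{1},\cO(\delta))$ is an indeterminacy point, and the tree above it is not contained in $T$. So $k$ is at least the number of distinct zeros of $g$, which is positive. This is a contradiction if $r=2$. If $r=1$, it forces $g = (1-cz)^{\delta}$ for some $c \in \CC$. But $g'(0)=0$ then gives $g=1$, again a contradiction.
\end{proof}

\begin{lemma} \label{lemm:grr}
We have
\begin{equation*}
\deg \Lambda \ \geq \ \ch_{2}(\cE) \cdot f_{*}[S] + (2-r)\frac{e-2}{2}\,\ell + \sum_{i \in I_{+}} \frac{e_{i}}{2} + \sum_{i \in I_{-}} \frac{2 - e_{i}}{2}.
\end{equation*}
\end{lemma}

\begin{proof}
By \eqref{eq:free} the sheaf $R^{1}\pi_{*}(\cN(E_{+}))$ is torsion, so $\deg \Lambda \geq \deg R\pi_{*}(\cN(E_{+}))$. Since $R\pi_{*}\cO_{S} = \cO_{B}$, for a vector bundle $\mathcal{F}$ and a divisor $G$ on $S$ the Riemann--Roch formula reads
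\begin{equation*}
\deg R\pi_{*}(\mathcal{F}(G)) = \ch_{2}(\mathcal{F}) + \frac{1}{2}c_{1}(\mathcal{F}) \cdot (2G - \omega_{\pi}) + \frac{\operatorname{rk} \mathcal{F}}{2}\, G \cdot (G - \omega_{\pi}).
\end{equation*}
We apply this to the first two terms of \eqref{eq:twisted}, using \eqref{eq:omega} and \eqref{eq:intersections}.

For $G = E_{+} - \sigma$ we have $G - \omega_{\pi} = \Gamma - E_{-}$, which is orthogonal to $G$. Hence
\begin{equation*}
\deg R\pi_{*}(f^{*}\cE(E_{+}-\sigma)) = \ch_{2}(\cE) \cdot f_{*}[S] + \frac{1}{2}\Big( (2-r)e\ell + \sum_{i \in I_{+}} e_{i} - \sum_{i \in I_{-}} e_{i} \Big).
\end{equation*}
For $G = \Gamma - E_{-}$ we have $G - \omega_{\pi} = 2G - (E_{+} - \sigma)$. Hence
\begin{equation*}
\deg R\pi_{*}\cO_{S}(\Gamma - E_{-}) = G^{2} = (2-r)\ell - |I_{-}|.
\end{equation*}
The difference of these two numbers is the stated bound.
\end{proof}

\subsection{Comparison with the log tangent bundle}

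Fix $b \in B$. Write $R = \cO_{B,b}$, let $\tau$ be a local parameter, and let $S_{R}$ be the base change of $S$ to $R$. We trivialize $\cL$ near $b$, so that $F$ is an $R$-point of $P \setminus \{o\}$. An element $v \in \Lambda_{b}$ determines a tangent vector to $\Mbar$ along the generic point of $B$. Thus for a rational $1$-form $\alpha$ on $\Mbar$ that is regular at the image of this generic point, we get a rational function $\alpha(v)$ on $B$. We estimate this function for the two kinds of forms in Lemma \ref{lemm:generators}.

\begin{lemma} \label{lemm:coefficients}
If $g$ is a function on $W$ that is regular at $\nu(h(b))$, then $dg(v) \in R$ for every $v \in \Lambda_{b}$.
\end{lemma}

\begin{proof}
Consider the image of $v$ in $H^{0}(S_{R},\cN(E))$. Twisting \eqref{eq:normal} by $E$ and using $R^{1}\pi_{*}\cO_{S}(\Gamma) = 0$, we can lift it to a section of $f^{*}\cE(E - \sigma)$ on $S_{R}$. This gives a section $u$ of $f^{*}T_{\PP^{m}}(E - \sigma_{0})$. Now consider the twisted Euler sequence
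\begin{equation*}
0 \to \cO_{S}(E - \sigma_{0}) \to \big(f^{*}\cO(1) \otimes \cO_{S}(E - \sigma_{0})\big)^{\oplus (m+1)} \to f^{*}T_{\PP^{m}}(E - \sigma_{0}) \to 0.
\end{equation*}
By \eqref{eq:pushforward} we have $H^{1}(S_{R},\cO(E - \sigma_{0})) = H^{1}(\PP^{1}_{R},\cO(-1)) = 0$. So $u$ lifts to a section $G = (G_{0},\ldots,G_{m})$ of the middle term.

The complement of the exceptional locus in $S_{R}$ is $\PP^{1}_{R}$ minus finitely many closed points, and there $f$ is given by $F$ and $f^{*}\cO(1) = \cO(\delta)$. Sections of a line bundle extend over these points. Thus the $G_{i}$ are polynomials of degree at most $\delta$ \emph{with coefficients in $R$} that vanish at $z=0$, and $v$ is represented by $F + \eta G$. If $r=1$, we subtract from $G$ the infinitesimal reparametrization
\begin{equation*}
\frac{G_{0}'(0)}{\delta}\,(\delta z F - z^{2}F'),
\end{equation*}
which also has coefficients in $R$, to arrange that $G_{0}'(0)=0$. Now $F + \eta G$ is an $R[\eta]$-point of $P \setminus \{o\}$. Its image in $W$ is an $R[\eta]$-point representing the image of $v$, and the lemma follows.
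\end{proof}

\begin{lemma} \label{lemm:boundary}
Suppose that $h(b) \in D$ and let $\theta$ be as in Lemma \ref{lemm:generators}. Let $k_{b}$ be the number of indices $i \in I_{+}$ such that $E_{i}$ lies over $b$. Then $(d\theta/\theta)(v) \in \tau^{-k_{b}}R$ for every $v \in \Lambda_{b}$.
\end{lemma}

\begin{proof}
Each $E_{i}$ is reduced, so on $S_{R}$ we have $E_{+} \leq k_{b}S_{b}$. Therefore $\tau^{k_{b}}v$ is the image of a section $w$ of $\cN$ on $S_{R}$.

On an affine open cover $\{U_{\alpha}\}$ of $S_{R}$ lift $w$ to sections $u_{\alpha}$ of $f^{*}\cE(-\sigma)$. By \eqref{eq:normal} we have $u_{\alpha} - u_{\beta} = df(\xi_{\alpha\beta})$ for a cocycle $\xi_{\alpha\beta}$ with values in $\omega_{\pi}^{-1}(-\sigma)$. The $\xi_{\alpha\beta}$ are $R$-linear derivations vanishing along $\sigma$. We use them to glue the trivial deformations of the $U_{\alpha}$ to a locally trivial deformation of the pointed curve $S_{R}$ over $R[\eta]$, on which the maps $f + \eta u_{\alpha}$ glue to a map to $X$. Over the fraction field of $R$ this deformation represents $\tau^{k_{b}}v$. Lemma \ref{lemm:logtangent} shows that $(d\theta/\theta)(\tau^{k_{b}}v) \in R$.
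\end{proof}

Note that while many sections of $\cN$ acquire poles when we twist by $E_{+}$, only a single linear functional obstructs them from lying in $\cT$.

\begin{proof}[Proof of Theorem \ref{theo:inequality}:]
By Lemma \ref{lemm:torsionfree}, both $\Lambda$ and $\cT$ are subsheaves of their common generic fiber. If $h(b) \notin D$, then Lemma \ref{lemm:generators} and Lemma \ref{lemm:coefficients} show that $\Lambda_{b} \subset \cT_{b}$. If $h(b) \in D$, the same lemmas and Lemma \ref{lemm:boundary} show that $\Lambda_{b} \cap \cT_{b}$ is the kernel of the $R$-linear map
\begin{equation*}
d\theta/\theta: \Lambda_{b} \to \tau^{-k_{b}}R/R.
\end{equation*}
So $\Lambda \cap \cT$ has colength at most $\sum_{b} k_{b} = |I_{+}|$ in $\Lambda$. It follows that $\deg \cT \geq \deg \Lambda - |I_{+}|$, and we conclude by Lemma \ref{lemm:grr}.
\end{proof}

\section{Existence of rational surfaces}

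\subsection{Finding rational curves in moduli}

We now bring in the assumption on the second Chern character.

\begin{proposition} \label{prop:uniruled}
In the setting of Section \ref{sect:compactification}, suppose that $\ch_{2}(\cE)$ is generically nef and that $x$ lies outside the set $Z$ of Definition \ref{defi:gennef}. Then a general point of $\Mbar$ lies on a rational curve $L$. If $r=1$, we may choose $L$ so that $A \cdot L \leq 4$.
\end{proposition}

\begin{proof}
Let $B_{0} \subset \Mbar$ be a general complete intersection of very ample divisors, or $B_{0} = \Mbar$ if $\dim \Mbar = 1$. Then $B_{0}$ is a smooth curve contained in $V$ and it passes through a general point of $\Mbar$. Choose a finite cover $h: B \to B_{0}$ and a surface $S$ as in Section \ref{sect:surface}, so that $h$ is a test curve. Either $f_{*}[S] = 0$, or $f(S)$ is an integral surface containing $x$. In both cases $\ch_{2}(\cE) \cdot f_{*}[S] \geq 0$. Theorem \ref{theo:inequality} yields
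\begin{equation} \label{eq:final}
-K_{\Mbar} \cdot B_{0} \ \geq \ D \cdot B_{0} + (2-r)\frac{e-2}{2}\, A \cdot B_{0}.
\end{equation}

Suppose $r=1$. Then $\dim \Mbar = e-2 > 0$ and $D \cdot B_{0} \geq 0$, so $K_{\Mbar} \cdot B_{0} < 0$. Theorem \ref{theo:mm} gives a rational curve $L$ through any point of $B_{0}$ with
\begin{equation*}
A \cdot L \leq 2(e-2) \cdot \frac{2}{e-2} = 4.
\end{equation*}

Suppose $r=2$. We claim that $B_{0}$ meets $D$. Otherwise there are no indeterminacy points, so $S = S'$ and $f^{*}\cO(1) = \cO(\delta\sigma_{\infty})$. This line bundle has degree $\delta\ell > 0$ on $\sigma_{\infty}$, although $f(\sigma_{\infty}) = y$. Thus $D \cdot B_{0} > 0$. By \eqref{eq:final} we have $K_{\Mbar} \cdot B_{0} < 0$ and Theorem \ref{theo:mm} applies.
\end{proof}

\subsection{Proving main results}

We prove Theorem \ref{theo:moduli} and Theorem \ref{theo:freecurve} directly for a pair $(X,\Delta)$ such that $\ch_{2}(T_{X}(-\log\Delta))$ is generically nef and for curves disjoint from $\Delta$. This also establishes Theorem \ref{theo:log}.

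\begin{proof}[Proof of Theorem \ref{theo:moduli}:]
Choose an embedding $X \subset \PP^{m}$ and let $\delta$ be the degree of the curves parametrized by $Y$. By assumption $\ev: Y \to X^{r}$ is dominant with fibers of positive dimension, and a general point of $Y$ is a map from $\PP^{1}$ with image disjoint from $\Delta$. Each component of a very general fiber is therefore birational to one of the varieties $\Mbar$ of Section \ref{sect:compactification}. By Proposition \ref{prop:uniruled}, a general point of this component lies on a rational curve contained in the fiber. These points are not contained in a countable union of proper closed subsets of $Y$. Lemma \ref{lemm:specialize} shows that every point of $Y$ lies on a rational curve $L$ contracted by $\ev$.

When $r=1$ we can say more. The bound $A \cdot L \leq 4$ and \eqref{eq:degree} show that the curves we started with have $\cH$-degree at most $4\delta^{2}$. So by Lemma \ref{lemm:specialize} we can choose the curve $L$ through any point of $Y$ to satisfy
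\begin{equation} \label{eq:hbound}
\cH \cdot L \leq 4\delta^{2}.
\end{equation}

For the last statement of the theorem, take a general map $g: \PP^{1} \to X$ in the given component of $\Mbar_{0,0}(X)$, add a marked point, and take $L$ through the resulting point of $\Mbar_{0,1}(X)$. Since $\ev$ is constant on $L$ and $g$ has finite fibers, $L$ is not contracted by the map forgetting the marking. Its image is a rational curve through $[g]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:freecurve}:]
Let $g: \PP^{1} \to C$ be the normalization and mark any point of $\PP^{1}$. By the previous proof there is a rational curve $L \subset \Mbar_{0,1}(X)$ through $[g]$ which is contracted by $\ev$ and satisfies \eqref{eq:hbound}.

Maps that have smooth domain and are birational onto their image form an open subset of $\Mbar_{0,1}(X)$ containing $[g]$. They have no non-trivial automorphisms, so this open set carries a universal family. Let $U$ be its preimage in the normalization of $L$. The universal family pulls back to a $\PP^{1}$-bundle with a section over the rational curve $U$, whose total space is a rational surface. Let $\Sigma \subset X$ be the closure of its image. Then $\Sigma$ is irreducible and contains $C$.

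If $\Sigma$ were equal to $C$, then every map parametrized by $U$ would be a normalization of $C$ whose marked point has a prescribed image. There are only finitely many such pointed maps up to isomorphism, whereas $L$ is a curve. Hence $\Sigma$ is a surface. It is unirational, so it is rational by Castelnuovo's theorem. Finally, $\deg \Sigma \leq \cH \cdot L \leq 4\delta^{2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:finitesets}:]
By \cite[IV.3.9 Theorem]{Kollar96} there is a very free map $\PP^{1} \to X$ whose image $C$ contains the given finite set. Ampleness of a vector bundle can be checked on a finite cover, so the normalization of $C$ is also very free. In particular $-K_{X} \cdot C \geq \dim X + 1 \geq 3$, and we apply Theorem \ref{theo:freecurve}.
\end{proof}

\subsection{Examples}

Our first example shows that Theorem \ref{theo:inequality} is sharp in every degree.

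\begin{example}
Let $X = \PP^{n}$ with $n \geq 2$, let $\Delta = 0$, and let $r=1$. Then $\Mbar = W$ has $n$ coordinates of weight $1$ and $n+1$ coordinates of each weight $2,\ldots,\delta$. The tuples with a common zero have codimension at least $2$, so $D = 0$ and there are no indeterminacy points over a test curve. We find
\begin{equation*}
-K_{\Mbar} \cdot h_{*}B = \left( (n+1)\frac{\delta(\delta+1)}{2} - 1 \right)\ell = \frac{n+1}{2}\delta^{2}\ell + \frac{(n+1)\delta - 2}{2}\,\ell.
\end{equation*}
The two terms on the right are $\ch_{2}(X) \cdot f_{*}[S]$ and $\frac{e-2}{2}\ell$.
\end{example}

The second shows that Definition \ref{defi:gennef} is weaker than nefness, even for Fano manifolds.

\begin{example}
Let $X$ be the blow-up of $\PP^{n}$, $n \geq 3$, along a linear subspace of codimension $2$. Let $H$ be the pullback of a hyperplane and let $Q \cong \PP^{n-2} \times \PP^{1}$ be the exceptional divisor. Using $(H-Q)^{2} = 0$ we compute
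\begin{equation*}
2\ch_{2}(X) = (n-1)H^{2} + Q^{2} = (n-2)H^{2} + 2H \cdot Q.
\end{equation*}
This class is non-negative on every surface not contained in $Q$. However, it has degree $-2$ on the product of a line in $\PP^{n-2}$ with $\PP^{1}$.
\end{example}

\end{document}
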